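\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\bH}{\mathbb H}
\newcommand{\bL}{\mathbb L}
\newcommand{\bX}{\mathbb X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
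\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bz}{\mathbf z}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[The rank over Hilbert class fields]{An upper bound for the rank of elliptic curves over Hilbert class fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over $\Q$ and let $D<0$ be a discriminant satisfying the Heegner condition. The rank of $E$ over the Hilbert class field of $\Q(\sqrt D)$ is conjectured to be asymptotic to the class number $h(D)$. We prove that it is at most $(4+o(1))h(D)$ for almost all $D$ and, with the recent zero-free half-plane for Dirichlet $L$-functions, for every prime discriminant $D=-p$. In the latter case we obtain the order of magnitude of the $p^\infty$-Selmer corank. The proof rests on a reciprocity law for Heegner points at the ramified primes and on the Chowla--Selberg formula.
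\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}
Heegner points are expected to account for almost all of the rank of an elliptic curve over a Hilbert class field. In this paper we prove an upper bound for that rank which is within a constant factor of the expected value.

\subsection{Main result.}
Fix an elliptic curve $E/\Q$ of conductor $N$. Let $D<-4$ be a fundamental discriminant satisfying the \emph{Heegner condition}: the primes dividing $N$ split in $K=\Q(\sqrt D)$. Let $\Cl_D$ be the class group, $h(D)$ its order and $H_D$ the Hilbert class field. As in \cite{T1} we put
\begin{equation}
\cL_D:=\frac12\log|D|+\frac{L'}{L}(1,\chi_D).
\end{equation}
For a prime $p$ let $s_p$ be the $\Z_p$-corank of the $p^\infty$-Selmer group of $E$ over $H_D$. It decomposes according to the characters $\chi:\Cl_D\to\overline\Q_p^\times$:
\begin{equation}
\rank E(H_D)\le s_p=\sum_\chi s_p(\chi).
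\end{equation}
Here $s_p(\chi)$ is the dimension of the $\chi$-eigenspace of $H^1_f(H_D,V_pE)\otimes\overline\Q_p$.

\begin{theorem}\label{th:prime}
Let $D=-p$ be a prime discriminant satisfying the Heegner condition, with $p$ large enough in terms of $E$. Then
\begin{equation}\label{eq:main}
h(D)\le s_p\le h(D)\Bigl(1+\frac{4\cL_D+2\log h(D)+O_E(1)}{\log|D|}\Bigr).
\end{equation}
\end{theorem}

To evaluate the right-hand side we use $h(D)\ll|D|^{1/2}\log|D|$ and
\begin{equation}\label{eq:LD}
\cL_D=\frac12\log|D|+O(\log\log|D|).
\end{equation}
By Littlewood's argument, \eqref{eq:LD} follows from any fixed zero-free half-plane for $L(s,\chi_D)$. It therefore holds for all $D$ by the recent theorem of OpenAI \cite{OA} that no Dirichlet $L$-function vanishes in $\operatorname{Re}s>7/8$.

\begin{corollary}\label{cor:four}
For $D=-p$ as in Theorem~\ref{th:prime},
\begin{equation}\label{eq:four}
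\rank E(H_D)\le s_p\le\Bigl(4+O_E\Bigl(\frac{\log\log|D|}{\log|D|}\Bigr)\Bigr)h(D).
\end{equation}
In particular $s_p\asymp h(D)$. Moreover $1\le s_p(\chi)\le3$ for at least $(\frac14-o(1))h(D)$ characters $\chi$.
\end{corollary}

\begin{remark}
The preprint \cite{OA} enters only through \eqref{eq:LD}. The classical zero-density theorems \cite[Chapter 10]{IK} already give \eqref{eq:LD} for all but $O_\varepsilon(x^\varepsilon)$ discriminants with $|D|\le x$, the implied constant depending on $\varepsilon$. Theorems~\ref{th:prime}, \ref{th:almost} and \ref{th:div} do not use \cite{OA}.
\end{remark}

\begin{remark}
The prime $p$ may be ordinary, anomalous or supersingular for $E$, and $E$ may have complex multiplication. Nothing is assumed about the structure of $\Cl_D$.
\end{remark}

\begin{remark}
The substance of \eqref{eq:main} is the upper bound. Lower bounds of this kind are known from parity theorems \cite{Ne}. Ours is a by-product of the proof.
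\end{remark}

\subsection{Ranks in the family of class group twists.}
Let $f$ be the newform attached to $E$. Each $L(s,f\times\chi)$ has root number $-1$. If $L'(1/2,f\times\chi)\ne0$, the $\chi$-part of $E(H_D)$ has rank one, by Gross--Zagier \cite{GZ} and Bertolini--Darmon \cite{BD}. This should be the case for almost all $\chi$, and one expects $\rank E(H_D)\sim h(D)$. The following was known.
\begin{itemize}
\item[(A)] \emph{The first moment.} Templier \cite{T1} evaluated the average of $L'(1/2,f\times\chi)$ over $\chi$ for prime discriminants, by estimating sums of Hecke eigenvalues along $n^2+|D|$. The main term is governed by $\cL_D$.
\item[(B)] \emph{Lower bounds.} Following work of Michel and Venkatesh \cite{MV}, Templier \cite{T2} proved $\rank E(H_D)\ge|D|^\delta$ for large $|D|$, with an absolute $\delta>0$.
\item[(C)] \emph{Upper bounds.} A $2$-descent gives $\rank E(H_D)\ll_E h(D)\log|D|$. The explicit formula gives $O(h(D))$ if one assumes both the Riemann hypothesis for all $L(s,f\times\chi)$ and the Birch and Swinnerton-Dyer conjecture.
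\end{itemize}
We know of no earlier improvement on the descent bound that avoids these conjectures. There are two obstacles to an analytic proof. The family has about $|D|^{1/2}$ members of conductor about $D^2$, so the second moment needed for a zero-density theorem near the central point is out of reach. In addition, the analytic rank is not known to bound the algebraic rank once it exceeds one.

\subsection{Composite discriminants.}
The method applies to any $D$ whose divisors are not too crowded.

\begin{definition}
Let $\rho>0$. We call $D$ \emph{$\rho$-spaced} if the numbers $\sqrt{|D|}/d$, for $d\mid D$ and $1\le d\le\sqrt{|D|}$, are at least $\rho$ and differ from one another by at least $\rho$.
\end{definition}

A prime discriminant is $\rho$-spaced as soon as $|D|\ge\rho^2$.

\begin{theorem}\label{th:almost}
There is $\rho=\rho(E)$ such that every $\rho$-spaced fundamental discriminant $D$ satisfying the Heegner condition has
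\begin{equation}\label{eq:almost}
\rank E(H_D)\le h(D)\Bigl(1+\frac{4\cL_D+2\log h(D)+O_E(1)}{\log|D|-O_E(1)}\Bigr).
\end{equation}
Among the fundamental discriminants satisfying the Heegner condition, all but a set of density zero have $\rank E(H_D)\le(4+o(1))h(D)$.
\end{theorem}

\subsection{Outline of the proof.}
The starting point is the congruence $\alpha\equiv\bar\alpha\pmod{\sqrt D}$ for $\alpha\in\cO_K$. Consider the $h(D)$ unramified Hecke characters $\psi$ with $\psi((\alpha))=\alpha/\bar\alpha$. Taken together, they are congruent to the class group characters modulo $\sqrt D$, and this modulus is as large as the family itself.

For these $\psi$ the root number of $L(s,f\times\psi)$ is $+1$. The product of the corresponding toric periods is a determinant $\Delta_D$ of values of $f$ at CM points. We prove three statements about it.
\begin{itemize}
\item $\Delta_D\ne0$. The reason is that the characters $\psi$, unlike the $\chi$, fall into very few Galois orbits.
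\item Up to a harmless denominator, $\Delta_D$ is an algebraic integer of size at most about $(h(D)^{1/2}e^{\cL_D})^{h(D)}$. The term $\cL_D$ comes from the Chowla--Selberg formula.
\item For large $p\mid D$, the number $\Delta_D$ is divisible by $\sqrt p$ to the power $\sum_\chi\lfloor s_p(\chi)/2\rfloor$.
\end{itemize}
The product formula then bounds the average of $\lfloor s_p(\chi)/2\rfloor$.

The third statement is the main one. Kolyvagin's method shows that the anticyclotomic Heegner class vanishes at $\chi$ to order at least $\lfloor s_p(\chi)/2\rfloor$. To transfer this to $\psi$ we need an integral reciprocity law at a ramified prime. We construct one from the restriction of the modular parametrization to the supersingular discs. Its values on a disc are Heegner points, and its derivative is $f$.

\begin{remark}
When \eqref{eq:LD} holds, the bound obtained for the average of $\lfloor s_p(\chi)/2\rfloor$ is $\frac32+o(1)$. Any bound below $1$ would give $s_p(\chi)=1$ for a positive proportion of $\chi$. We do not reach this, and the conjecture $\rank E(H_D)\sim h(D)$ remains open.
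\end{remark}

\subsection{Relation to earlier methods.}
The use of Galois conjugacy for unramified twists of a Hecke character is due to Rohrlich \cite{Ro}. The comparison of $\cL_D$ with the root discriminant of $H_D$ appears in Granville--Stark \cite{GS}.

The induction in section~\ref{sec:koly} is modelled on Darmon \cite{Da}; see also Bertolini \cite{Be} and Howard \cite{Ho}. We give it in full because we must allow $p\mid D$, $p\mid h(D)$ and any $\chi$. At supersingular primes we use the signed construction of Kobayashi \cite{Ko}, adapted to anticyclotomic towers by Darmon--Iovita \cite{DI} and Castella--Wan \cite{CW}. Lei and Neamti \cite{LN} have recently obtained anticyclotomic divisibilities that allow $p$ to ramify in $K$, in a potentially ordinary setting.

Encoding a compatible system in one power series goes back to Coleman \cite{Co}. For $p$ split in $K$, the link between Heegner points and the periods of $f$ against $\psi$ is the theorem of Bertolini--Darmon--Prasanna \cite{BDP} and the reciprocity law of Castella--Hsieh \cite{CH}. For non-split $p$, Andreatta and Iovita \cite{AI} interpolate such periods for characters that are sufficiently ramified at $p$. We need unramified characters and no loss of powers of $p$, which is what section~\ref{sec:disc} provides.

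\subsection{Notation and convention.}
We write $h=h(D)$ and $H=H_D$. The Fourier coefficients of $f$ are $a_n$. We fix $\varphi:X_0(N)\to E$ with $\varphi(\infty)=0$ and a N\'eron differential $\omega_E$, so that $\varphi^*\omega_E=c_E\,2\pi if(z)\,dz$ with $c_E\in\Q^\times$. We also fix an ideal $\fn$ with $\cO_K/\fn\simeq\Z/N\Z$, and an elliptic curve $A$ over $\overline\Q\subset\CC$ with $A(\CC)=\CC/\cO_K$. The absolute Galois group of a field $\cK$ is $G_\cK$.

\subsection{Structure of the paper.}
Section~\ref{sec:det} treats the size and the nonvanishing of $\Delta_D$. Section~\ref{sec:tower} sets up the Heegner classes. The reciprocity law is proved in section~\ref{sec:disc} and the order of vanishing is bounded in section~\ref{sec:koly}. Section~\ref{sec:proof} combines these results.

\section{A determinant of CM values.}\label{sec:det}

\subsection{Definition.}
We view $f$ as an algebraic modular form over $\Q$. It is a function of triples $(B,C,\omega)$, with $B$ an elliptic curve, $C$ a cyclic subgroup of order $N$ and $\omega$ an invariant differential. It is homogeneous of degree $-2$ in $\omega$.

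Over a suitable number field $\cK$, the curve $A$ has good reduction everywhere and its module of N\'eron differentials has a generator $\omega$. For a fractional ideal $\fa$ let $A_\fa=\CC/\fa^{-1}$. Let $\omega_\fa$ be the differential that pulls back to $\omega$ under the natural quasi-isogeny $A\to A_\fa$. Put
\begin{equation}
F(\fa):=(\mathrm N\fa)^{-1}f(A_\fa,A_\fa[\fn],\omega_\fa)\in\overline\Q.
\end{equation}
By homogeneity, $F(\alpha\fa)=(\alpha/\bar\alpha)F(\fa)$ for $\alpha\in K^\times$. Hence
\begin{equation}
\Delta_D:=\det\bigl(F(\fa_i\fa_j^{-1})\bigr)_{1\le i,j\le h}
\end{equation}
does not depend on the representatives $\fa_1,\dots,\fa_h$ of $\Cl_D$.

Let $\psi$ run over the $h$ characters of the group of fractional ideals such that $\psi((\alpha))=\alpha/\bar\alpha$. Each $\psi^{-1}F$ is a function on $\Cl_D$, and the formula for a group determinant gives
\begin{equation}\label{eq:factor}
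\Delta_D=\prod_\psi\Pi(\psi),\qquad \Pi(\psi):=\sum_{i=1}^h\psi(\fa_i)^{-1}F(\fa_i).
\end{equation}
By Waldspurger's formula $|\Pi(\psi)|^2$ is proportional to a central value of $f$ twisted by $\psi$. We shall not need this.

\subsection{The size of the determinant.}

\begin{proposition}\label{prop:size}
There is an integer $M=M(E)\ge1$ such that $M^h\Delta_D$ is an algebraic integer. If it is nonzero, then
\begin{equation}\label{eq:size}
\frac{\log|\mathrm N_{\Q(\Delta_D)/\Q}(M^h\Delta_D)|}{[\Q(\Delta_D):\Q]}\le h\Bigl(\cL_D+\frac12\log h+O_E(1)\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
The function $f^6/\eta^{24}$ is regular on $Y_0(N)$, hence integral over $\Q[j]$. Choose $M$ such that $(Mf)^6/\eta^{24}$ is integral over $\Z[j]$. Given a prime $\ell$, take the $\fa_i$ prime to $\ell$ and let $\fa=\fa_i\fa_j^{-1}$. Then $\omega_\fa$ generates the N\'eron differentials above $\ell$, so the discriminant of $(A_\fa,\omega_\fa)$ is a unit there. Since $j(A_\fa)$ is an algebraic integer, $MF(\fa)$ is integral above $\ell$. This proves the first claim.

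Enlarge $\cK$ so that it contains the entries of the matrix. For $\sigma:\cK\to\CC$ let $v_\sigma$ be the covolume of the period lattice of $(A,\omega)^\sigma$. The covolume for $(A_\fa,\omega_\fa)^\sigma$ is $v_\sigma/\mathrm N\fa$. As $\operatorname{Im}(z)|f(z)|$ is bounded, we have $|\sigma F(\fa)|\ll_E v_\sigma^{-1}$ for every $\fa$. Hadamard's inequality gives
\[
\log|\sigma\Delta_D|\le h\Bigl(-\log v_\sigma+\frac12\log h+O_E(1)\Bigr).
\]
Up to an absolute constant, the average of $-\log v_\sigma$ over $\sigma$ is twice the Faltings height of $A$. By the Chowla--Selberg formula it is $\cL_D+O(1)$; see \cite[\S2.1]{T1}.
\end{proof}

\subsection{Nonvanishing.}
We recall a consequence of the reduction theory of binary quadratic forms. Every class in $\Cl_D[2]$ contains a primitive ideal $\fd$ with
\begin{equation}\label{eq:ambig}
\fd^2=(d),\qquad d\mid D,\qquad 1\le d\le\sqrt{|D|}.
\end{equation}
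One takes $d=a$ for the reduced forms $(a,0,c)$ and $(a,a,c)$, and $d=2a-b$ for $(a,b,a)$. Since $d$ determines $\fd$, different classes give different $d$.

\begin{lemma}\label{lem:kummer}
The conjugates of $\psi$ under $G_K$ are the $\psi\chi$, where $\chi$ runs over the characters of $\Cl_D$ that are trivial on $\Cl_D[2]$.
\end{lemma}

\begin{proof}
By \eqref{eq:ambig} we have $\psi(\fd)=\pm1$. So $\psi(\fa)\in K$ whenever $\fa^2$ is principal, and every conjugate of $\psi$ has the stated form. It remains to count the conjugates.

Let $\mathcal M$ be the group generated by $K^\times$ and the values of $\psi$. Taking $h$-th powers shows that $\psi(\fa)$ generates the ideal $\fa\bar\fa^{-1}$. Hence $\psi(\fa)$ can be a root of unity times an element of $K$ only if $\fa^2$ is principal. It follows that $\mathcal M/K^\times\simeq\Cl_D/\Cl_D[2]$ and that the only roots of unity in $\mathcal M$ are $\pm1$. Also $1\pm i\notin\mathcal M$, as $(1\pm i)^2/2=\pm i$.

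Kneser's theorem \cite{Kn} states that $[K(\mathcal M):K]=[\mathcal M:K^\times]$ provided that every root of unity of odd prime order in $\mathcal M$ lies in $K$, and that $1\pm i\in\mathcal M$ only if $i\in K$. So $\psi$ has $[\Cl_D:\Cl_D[2]]$ conjugates.
\end{proof}

\begin{proposition}\label{prop:nonzero}
There is $\rho=\rho(E)$ such that $\Delta_D\ne0$ whenever $D$ is $\rho$-spaced.
\end{proposition}

\begin{proof}
Suppose that $\Pi(\psi)=0$. For $\sigma\in G_K$ the curve $A^\sigma$ is $\cO_K$-isomorphic to some $A_\fb$. Hence $\sigma F(\fa)=c_\sigma F(\fa\fb)$ for all $\fa$, with $c_\sigma\ne0$, and so $\Pi(\sigma\psi)=0$. By Lemma~\ref{lem:kummer} and orthogonality, the sum of $\psi^{-1}F$ over each coset of $\Cl_D[2]$ vanishes. In particular
\begin{equation}\label{eq:genus}
\sum_\fd\psi(\fn\fd)F((\fn\fd)^{-1})=0,
\end{equation}
with one ideal $\fd$ as in \eqref{eq:ambig} for each class in $\Cl_D[2]$.

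Put $t_d=\sqrt{|D|}/d$. The ideal $\fn\fd$ is primitive. So there is $z_d$ with $\operatorname{Im}z_d=t_d/2N$ such that
\[
\fn\fd=Nd(\Z+\Z z_d),\qquad \fd=Nd(N^{-1}\Z+\Z z_d).
\]
Up to a common factor, the terms of \eqref{eq:genus} have absolute values $t_d|f(z_d)|$. These are $(1+o(1))\,t_de^{-\pi t_d/N}$ as $\rho\to\infty$. Relative to the term with the smallest $t_d$, the others add up to at most $2\sum_{k\ge1}(1+k)e^{-\pi k\rho/N}$. This is less than $1$ for large $\rho$, which contradicts \eqref{eq:genus}.
\end{proof}

\begin{lemma}\label{lem:density}
For fixed $\rho$, the integers that are not $\rho$-spaced have density zero.
\end{lemma}

\begin{proof}
Ford \cite[Theorem 1]{Fo} shows that the number of $n\le x$ with a divisor in $(y,y^{1+u}]$ is $O(xu^\delta)$, with $\delta>0$ absolute, when $100\le y\le\sqrt x$ and $2y\le y^{1+u}\le y^2$. So we may discard the $n\le x$ having a divisor in $(\sqrt x/\log^5x,\sqrt x]$. We also discard the $n\le x/\log^2x$. For the remaining $n$, every divisor $d\le\sqrt n$ has $\sqrt n/d\ge\log^4x$.

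If two such divisors $d'<d$ violate the spacing condition, then $1<d/d'<1+\varepsilon$ with $\varepsilon=\rho/\log^4x$. Write $d/d'=e/e'$ in lowest terms, so that $ee'\mid n$. For each $e'$ there are at most $\varepsilon e'$ choices of $e$. The number of such $n$ is thus at most $\varepsilon x\sum_{e'\le x}1/e'=o(x)$.
\end{proof}

\section{Heegner points along a ramified tower.}\label{sec:tower}

\subsection{Large primes.}\label{sec:large}
From now on $p$ is a prime divisor of $D$ with $p\ge p_0(E)$. We choose $p_0$, independently of $D$, so that:
\begin{itemize}
\item[(a)] $p\nmid6NM$ and $c_E$ is a $p$-adic unit;
\item[(b)] $E(K^{\mathrm{ab}})[p]=0$;
\item[(c)] the reduction of $f$ modulo $p$ is nonzero at some supersingular point.
\end{itemize}
Condition (c) holds for large $p$ because the number of zeros of $f$ modulo $p$ is bounded in terms of $N$. For (b) we use \cite{Se}. If $E$ has no complex multiplication, the image of $G_\Q$ on $E[p]$ contains the perfect group $SL_2(\mathbb F_p)$. Otherwise the image is the normalizer of a Cartan subgroup. The CM field of $E$ is ramified at a prime dividing $N$, so it is not contained in $H$. The commutators in the image of $G_K$ then include $(b/\bar b)^2$ for every $b$ in the Cartan subgroup, and (b) follows.

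Put $T=T_pE$ and $V=T\otimes\Q_p$. In both cases $V$ is absolutely irreducible under $G_H$, and some element of $G_K$ acts on $V$ as a scalar of infinite order.

\subsection{The tower.}
Fix an arbitrary embedding $\overline\Q\to\overline\Q_p$. Let $K_p$ be the completion of $K$, with integers $\cO_p$ and uniformizer $\pi=\sqrt D$. Let $L$ be the unramified quadratic extension of $K_p$. Its residue field is $k=\mathbb F_{p^2}$, and we put $W=W(k)$.

Let $K[c]$ be the ring class field of conductor $c$, and suppose $p\nmid c$. The prime above $p$ has square $(p)$, so $K[c]\subset L$. The field $L_n:=L\,K[p^n]=L\,K[cp^n]$ is totally ramified of degree $p^n$ over $L$. We put $\cG=\Gal(K[p^\infty]/K)$ and
\[
\Gamma=\Gal(K[p^\infty]/H)=\Gal(K[cp^\infty]/K[c])=\Gal(L_\infty/L).
\]

The curve $A$ has a model over $L$. Inertia acts on its torsion of order prime to $p$ through $\cO_K^\times=\{\pm1\}$ \cite{ST}, so after a quadratic twist it has good reduction. We fix such a model. The Frobenius of its reduction $\bar A/k$ is an element of $\cO_K$ of norm $p^2$, hence equals $\pm p$. So all subgroups of $A$ of order prime to $p$ are defined over $L$, and all endomorphisms of $\bar A[p^\infty]$ are defined over $k$.

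By the theory of complex multiplication, the action of $G_L$ on $T_pA$ identifies $\Gamma$ with $\cO_p^\times/\Z_p^\times\simeq\Z_p$. Let $\gamma$ be the generator represented by $1+\pi$, and write
\[
\Lambda=\Z_p[[\Gamma]]=\Z_p[[X]],\qquad\gamma=1+X.
\]
Galois groups act on group rings through the inverse of the tautological character. With this convention the isomorphisms of Shapiro's lemma carry the Galois action to multiplication in the group ring.

For any $c$ prime to $N$ let $Z_c\subset A$ be the subgroup generated by $1/c$. The Heegner point of conductor $c$ is
\[
y(c):=\varphi(A/Z_c,A[\fn])\in E(K[c]),
\]
where a level structure and its image under an isogeny are denoted alike. If $\fa$ is integral and prime to $Nc$, its Artin symbol sends $y(c)$ to $\varphi(A/(Z_c+A[\fa]),A[\fn])$.

\subsection{Regularization.}
Let $\cK$ be $L$, or $K[c]$ with $(c,Np)=1$. Let $\cK_n$ be the $n$-th layer of its $\Gamma$-extension. In the global case we use cohomology with restricted ramification. Write
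\[
w_n=(1+X)^{p^n}-1=X\Phi_1\cdots\Phi_n,
\]
where $\Phi_i$ is the $p^i$-th cyclotomic polynomial evaluated at $1+X$. The Kummer map embeds $E(\cK_n)\widehat\otimes\Z_p$ in $H^1(\cK_n,T)=H^1(\cK,T\otimes\Lambda/w_n)$.

A \emph{Hecke sequence} is a sequence $P_n\in E(\cK_n)\widehat\otimes\Z_p$, $n\ge0$, such that
\begin{equation}\label{eq:hecke}
\Tr_{\cK_{n+1}/\cK_n}P_{n+1}=a_pP_n-P_{n-1}\qquad(n\ge1).
\end{equation}
The points $y(cp^n)$ form one. Since $p\ge5$, there are two cases.
\begin{itemize}
\item If $p\nmid a_p$, let $\alpha_p$ be the unit root of $x^2-a_px+p$. Every $n\ge1$ is called \emph{admissible}. We put $w_n^-=1$ and $Q_n=\alpha_p^{-n}(P_n-\alpha_p^{-1}P_{n-1})$.
\item If $a_p=0$, the even $n\ge0$ are admissible. We let $w_n^-$ be the product of the $\Phi_i$ with $i\le n$ odd, and put $Q_n=(-1)^{n/2}P_n$.
\end{itemize}
In both cases $w_n^+:=w_n/w_n^-$ tends to $0$ in $\Lambda$.

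\begin{lemma}\label{lem:reg}
For each Hecke sequence $P$ there is a unique $\bz(P)\in H^1(\cK,T\otimes\Lambda)$ such that $w_n^-\bz(P)$ has image $Q_n$ in $H^1(\cK,T\otimes\Lambda/w_n)$ for all admissible $n$. The map $\bz$ is $\Lambda$-linear. It commutes with Galois conjugation, with corestriction in $c$ and with localization from $K[c]$ to $L$.
\end{lemma}

\begin{proof}
In the first case \eqref{eq:hecke} says that the $Q_n$ are trace compatible, and there is nothing more to prove.

Suppose $a_p=0$. Then $E(\cK)[p]=0$. For $K[c]$ this is (b). For $L$ it holds because a point of order $p$ requires ramification index divisible by $p^2-1$. Hence for any quotient $\Lambda'$ of $\Lambda$ that is finite and free over $\Z_p$, the module $T\otimes\Lambda'$ has trivial $H^0$ and torsion-free $H^1$. We get an exact sequence
\[
0\to H^1(\cK,T\otimes\Lambda/w_n^+)\xrightarrow{\,w_n^-\,}H^1(\cK,T\otimes\Lambda/w_n)\to H^1(\cK,T\otimes\Lambda/w_n^-).
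\]
Relation \eqref{eq:hecke} reads $\Phi_nP_n=-P_{n-2}$, so $w_n^+Q_n=0$. The image of $Q_n$ on the right is killed by two coprime polynomials, hence is torsion, hence is zero. Thus $Q_n=w_n^-z_n$ for a unique $z_n$.

The trace of $Q_{n+2}$ to $\cK_n$ is $pQ_n$, and $w_{n+2}^-\equiv pw_n^-\pmod{w_n}$. By torsion-freeness $z_{n+2}$ maps to $z_n$. We take $\bz(P)=\varprojlim z_n$. The remaining assertions follow from uniqueness.
\end{proof}

\section{A reciprocity law on the supersingular disc.}\label{sec:disc}

\subsection{Statement.}
Let $\bL$ be a finite extension of $L$ containing the $h$-th roots of unity, with ring of integers $\cO$. It will serve as field of coefficients. The ring $\cR=\bL[[X]]$ is flat over $\Lambda$, and a subscript $\cR$ denotes extension of scalars.

Let $\bH=H^1(L,T\otimes\Lambda)$, a finitely generated $\Lambda$-module. We have $H^0(L,V)=H^2(L,V)=0$. The cohomology sequences for multiplication by $X^j$ therefore show that $\bH_\cR$ is free of rank $\dim H^1(L,V)=8$, and that
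\begin{equation}\label{eq:control}
\bH_\cR/X^j=H^1(L,T\otimes\cR/X^j).
\end{equation}
The Kummer image $H^1_f(L,V)$ has dimension $4$. For $g\in G_K$ and $(c,Np)=1$, let $\bz(g,c)\in\bH$ be the class attached to the Hecke sequence $(g\,y(cp^n))_n$ over $L$.

\begin{proposition}\label{prop:rec}
There are a $\Lambda$-submodule $\cF\subset\bH$, a $\Lambda$-linear map $\Col:\cF\to\cO_L[[X]]$, an element $X_0\in\pi\cO_L$ and a unit $u_0\in\overline\Z_p^\times$ with the following properties.
\begin{itemize}
\item[(i)] $\cF$ contains all the classes $\bz(g,c)$.
\item[(ii)] $\cF_\cR$ is a direct summand of $\bH_\cR$, and $\cF_\cR/X=H^1_f(L,V)\otimes\bL$.
\item[(iii)] If $g$ acts on $K[p^\infty]$ as the Artin symbol of an integral ideal $\fa$ prime to $Np$, then
\[
\Col(\bz(g,1))(X_0)=u_0F(\fa).
\]
\end{itemize}
\end{proposition}

The proof occupies the rest of this section.

\subsection{The disc.}
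Let $\bX=\bar A[p^\infty]$ and let $\cD=\operatorname{Spf}W[[t]]$ be its deformation space. The group $J=\operatorname{Aut}\bX$ is the unit group of the maximal order in the quaternion division algebra over $\Q_p$. It acts continuously on $\cD$, with $\Z_p^\times$ acting trivially. The deformation $A[p^\infty]$ is a point $\xi_0\in\cD(\cO_L)$, whose stabilizer is $\cO_p^\times$. In this way $\Gamma$ acts on $\cD$. By pull-back, both
\[
\Omega:=W[[t]]\,dt\quad\text{and}\quad\widehat E(W[[t]])
\]
become compact $\Lambda$-modules. Here $\widehat E$ is the formal group of $E$, evaluated on the maximal ideal. Let $\ev:\Omega\to\cO_L$ send $\theta$ to the value of $\theta/dt$ at $\xi_0$.

The Kodaira--Spencer map identifies $\Omega$, equivariantly under $J$, with the tensor product of the cotangent lines of the universal deformation and of its dual; see \cite{HG,KM}. We shall use three consequences. The signs depend on conventions and play no role.
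\begin{itemize}
\item[(K1)] An element of $J$ with residue class $b\in k^\times$ acts on the fibre of $\Omega$ at the closed point by $b^{\pm(p-1)}$.
\item[(K2)] $\ev(\gamma\theta)=\beta\ev(\theta)$, where $\beta=\bigl((1+\pi)/(1-\pi)\bigr)^{\pm1}$.
\item[(K3)] $\Omega$ is the square of the Hodge bundle $\underline\omega$, with the action of $J$ twisted by a power of the reduced norm.
\end{itemize}
We put $X_0=\beta-1\in\pi\cO_L$. The next lemma is the source of the integrality of $\Col$.

\begin{lemma}\label{lem:free}
The compact $\Lambda$-module $\Omega$ is a product of copies of $\Lambda$.
\end{lemma}

\begin{proof}
First, $\gamma$ has infinite order on $k[[t]]$. Otherwise an order of the field $K_p$ would act on the universal deformation over $k[[t]]$. This is impossible, since its geometric generic fibre is ordinary, with endomorphism ring $\Z_p\times\Z_p$.

Suppose that $0\ne\theta\in\Omega/p$ is fixed by $\gamma$. The norm of $1+\pi$ is $1$ modulo $p$. So by (K3), $\theta^{(p-1)/2}$ is an invariant section of $\underline\omega^{p-1}$. The Hasse invariant is another, and it has a simple zero. Their ratio is an invariant element of $k((t))$ of valuation $\frac{p-1}2\operatorname{ord}_t\theta-1$, which is nonzero as $p\ge5$. The closed subfield generated over $k$ by this ratio has finite index in $k((t))$. Then $\gamma$ has finite order, a contradiction.

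Thus $(p,X)$ is a regular sequence on $\Omega$. Lift a topological basis of $\Omega/(p,X)\Omega$ to a surjection from a product of copies of $\Lambda$. By regularity its kernel vanishes modulo $(p,X)$, so it vanishes by Nakayama's lemma.
\end{proof}

\subsection{The modular parametrization on the disc.}
Let $\cX$ be the set of triples $x=(B,C,\iota)$ over $k$, where $B$ is an elliptic curve, $C$ a cyclic subgroup of order $N$ and $\iota:\bX\to B[p^\infty]$ an isomorphism. The group $J$ acts by $xg=(B,C,\iota g)$. By the Serre--Tate theorem, a deformation of $\bX$ determines one of $(B,C)$. Applying $\varphi$, which extends over $\Z_p$, we obtain a map $\varphi_x:\cD\to E$ with $\varphi_{xg}=\varphi_x\circ g$. With $m_0=\#E(k)$, put
\[
\Psi_x:=m_0\varphi_x\in\widehat E(W[[t]]),\qquad\theta_x:=\varphi_x^*\omega_E\in\Omega.
\]
Under the Kodaira--Spencer map, $\theta_x$ is $c_E$ times the value of $f$ on the universal deformation of $(B,C)$.

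At $\xi_0$ we get a lift $(\widetilde B,\widetilde C)$ over $\cO_L$, with an isomorphism $\iota:A[p^\infty]\to\widetilde B[p^\infty]$. Define
\[
P_n(x):=\varphi(\widetilde B/\iota Z_{p^n},\widetilde C)\in E(L_n).
\]
If $u\in\cO_p^\times$ represents $\sigma\in\Gamma$, then $\sigma P_n(x)=P_n(xu)$.

The subgroup $Z_{p^n}$ corresponds to the lattice $M_n=p^{-n}\Z_p+\cO_p$ in $K_p$. For $n\ge1$, the lattices containing $M_n$ with index $p$ are $p^{-1}M_{n-1}$ and the $p$ translates of $M_{n+1}$ under $\Gamma^{p^n}$. So $(P_n(x))_n$ is a Hecke sequence. We write $\bz(x)\in\bH$ for its class. For $n=0$ the lattice $p^{-1}M_{n-1}$ is replaced by $\pi^{-1}\cO_p$, which gives
\begin{equation}\label{eq:bottom}
\Tr_{L_1/L}P_1(x)=a_pP_0(x)-P_0(x').
\end{equation}
Here $x'\in\cX$ is obtained by dividing $\widetilde B$ by the image of the kernel of $\pi$ on $A[p^\infty]$. Note that $P_0(x'')=P_0(x)$.

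\emph{We define $\cF$ to be the $\Lambda$-module generated by the $\bz(x)$, $x\in\cX$.}

Any $g\in G_K$ acts on $K[cp^\infty]$ as the product of an element of $\Gamma$ and the Artin symbol of an integral ideal $\fa$ prime to $Npc$. The isogeny $A\to A/(Z_c+A[\fa])$ has degree prime to $p$, so it defines an element $x\in\cX$. The Artin symbol sends $y(cp^n)$ to $P_n(x)$ for all $n$. This proves (i).

\subsection{The local condition.}

\begin{lemma}\label{lem:span}
The points $P_0(x)$, $x\in\cX$, span $H^1_f(L,V)$.
\end{lemma}

\begin{proof}
We first show that the numbers $\ev(\theta_x)$ span $L$ over $\Q_p$. By (K2) their span is a $K_p$-subspace. Every supersingular point of $X_0(N)$ occurs in $\cX$, since every supersingular curve is a quotient of $\bar A$ by a subgroup of order prime to $p$. By (a) and (c), some $\ev(\theta_x)$ is a unit. By (K1) there is $g\in J$ such that the residue of $\ev(\theta_{xg})/\ev(\theta_x)$ is not in $\mathbb F_p$. This ratio is not in $K_p$, so the span is $L$.

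Identify $H^1_f(L,V)$ with $L$ by the logarithm of $E$, and let $U\subset L$ be the $\Q_p$-span of the $\log P_0(x)$. The stabilizer of $\xi_0$ is not open in $J$. So there is a sequence $g_i\to1$ for which $\delta_i=t(g_i\xi_0)-t(\xi_0)$ is nonzero and tends to $0$. Passing to a subsequence, we may assume that $p^{-e_i}\delta_i\to\delta\in L^\times$ for suitable integers $e_i$.

The function $\log\varphi_x$ is analytic on the open unit disc, with differential $\theta_x$. As $P_0(xg_i)=\varphi_x(g_i\xi_0)$, we get
\[
\ev(\theta_x)\,\delta=\lim_{i\to\infty}p^{-e_i}\bigl(\log P_0(xg_i)-\log P_0(x)\bigr)\in U
\]
for every $x$. Hence $U=L$.
\end{proof}

We now prove (ii). If $a_p=0$, the image of $\bz(x)$ in $H^1(L,T)$ is $P_0(x)$. Otherwise it is $P_0(x)-\alpha_p^{-1}P_0(x')$ by \eqref{eq:bottom}, and $\alpha_p\ne\pm1$. In both cases Lemma~\ref{lem:span} shows that $\cF_\cR$ maps onto the four-dimensional space $H^1_f(L,V)\otimes\bL$. Since $\cR$ is a discrete valuation ring, it remains to show that $\rank_\Lambda\cF\le4$.

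For all but finitely many $n$, this rank is the dimension over $(\Lambda/\Phi_n)[1/p]$ of the span of $\cF$ in
\[
(\bH/\Phi_n)[1/p]\subset H^1(L,V\otimes\Lambda/\Phi_n).
\]
Take $n$ admissible. Then $w_n^-$ is prime to $\Phi_n$, so by Lemma~\ref{lem:reg} this span lies in the image of $H^1_f(L_n,V)\simeq L_n$. By the normal basis theorem, $L_n$ is generated by $[L:\Q_p]=4$ elements over $\Lambda[1/p]$. This proves (ii).

\subsection{The Coleman map.}

\begin{lemma}\label{lem:wd}
There is a $\Lambda$-linear map $\cF\to\Omega$ sending $\bz(x)$ to $\theta_x$ for every $x\in\cX$.
\end{lemma}

\begin{proof}
Let $n$ be even. The reduction of $A\to A/Z_{p^n}$ is purely inseparable of degree $p^n$, so it has the same kernel as multiplication by $p^{n/2}$. This makes $A[p^\infty]/Z_{p^n}$ a deformation of $\bX$, that is, a point $\xi_n\in\cD(\cO_{L_n})$. By construction $\varphi_x(\xi_n)=P_n(x)$. The $\xi_n$ are distinct, since their endomorphism rings are the distinct orders $\Z_p+p^n\cO_p$. Replacing $x$ by $xu$ and passing to the limit, we find
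\begin{equation}\label{eq:interp}
(\lambda\Psi_x)(\xi_n)=m_0\lambda P_n(x)\qquad(\lambda\in\Lambda,\ n\text{ even}).
\end{equation}

Suppose that $\sum\lambda_i\bz(x_i)=0$. Put $P_n=\sum\lambda_iP_n(x_i)$ and $\Psi=\sum\lambda_i\Psi_{x_i}$. By Lemma~\ref{lem:reg}, $Q_n=0$ for all admissible $n$. So either $P_n=\alpha_p^{-n}P_0$ for all $n$, or $P_n=0$ for all even $n$. In both cases $XP_n=0$ for even $n$.

By \eqref{eq:interp}, $X\Psi$ vanishes at all the $\xi_n$. It is given by an element of $W[[t]]$, so it is zero by the Weierstrass preparation theorem. Pulling back $\omega_E$ gives $m_0X\sum\lambda_i\theta_{x_i}=0$. Lemma~\ref{lem:free} now yields $\sum\lambda_i\theta_{x_i}=0$.
\end{proof}

By (K2), $\ev:\Omega\to\cO_L$ is a continuous $\Lambda$-linear map when $X$ acts on $\cO_L$ by $X_0$. By Lemma~\ref{lem:free}, $\Omega$ is projective among compact $\Lambda$-modules. So $\ev$ lifts through the evaluation map $\cO_L[[X]]\to\cO_L$ at $X_0$. We define $\Col$ as the map of Lemma~\ref{lem:wd} followed by such a lift. Then
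\[
\Col(\bz(x))(X_0)=\ev(\theta_x).
\]

It remains to compute $\ev(\theta_x)$ when $x$ is given by the isogeny $A\to A_\fa$. Let $\mathcal A$ be the universal deformation of $\bar A$ and $\widetilde\omega$ a generator of its invariant differentials. The isogeny lifts to an \'etale isogeny $\mathcal A\to\mathcal A_\fa$. Let $\widetilde\omega_\fa$ pull back to $\widetilde\omega$. Pull-back multiplies the de Rham pairing by the degree $\mathrm N\fa$, so the Kodaira--Spencer maps satisfy $\mathrm{KS}_{\mathcal A}(\widetilde\omega^2)=\mathrm N\fa\cdot\mathrm{KS}_{\mathcal A_\fa}(\widetilde\omega_\fa^2)$. Therefore
\[
\theta_x=c_E\,(\mathrm N\fa)^{-1}f(\mathcal A_\fa,C,\widetilde\omega_\fa)\,\mathrm{KS}_{\mathcal A}(\widetilde\omega^2).
\]
The last factor generates $\Omega$. At $\xi_0$, the differential $\widetilde\omega$ is a $p$-adic unit times the differential $\omega$ of section~\ref{sec:det}. So $\ev(\theta_x)=u_0F(\fa)$ with a unit $u_0$ independent of $\fa$. This proves (iii) and completes the proof of Proposition~\ref{prop:rec}.

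\section{A variation on Kolyvagin's method.}\label{sec:koly}

\subsection{Statement.}
Let $\bA=\Z_p[[\cG]]$. The sequence $y(p^n)$ defines a class
\[
\kappa\in H^1(H,T\otimes\Lambda)=H^1(K,T\otimes\bA).
\]
If $g_1,\dots,g_h$ represent $\cG/\Gamma$, the double coset formula gives
\begin{equation}\label{eq:loc}
\res_L\kappa=\sum_i\bz(g_i,1)\otimes g_i^{-1}\in\cF\otimes_\Lambda\bA.
\end{equation}

Fix a character $\chi:\Cl_D\to\cO^\times$. Define $Y\in X\cR$ by $(1+Y)^h=1+X$, so that $\cR=\bL[[Y]]$. For $g\in\cG$ write $g^h=\gamma^{e(g)}$ and put
\[
\widetilde\chi(g):=\chi(g)(1+Y)^{e(g)}\in\cO[[Y]]^\times.
\]
This character extends the tautological character of $\Gamma$. Let $T_j=T\otimes\cO[[Y]]/Y^j$, with $G_K$ acting on the second factor by $\widetilde\chi^{-1}$. There are exact sequences
\begin{equation}\label{eq:ses}
0\to T_1\xrightarrow{\,Y^{j-1}\,}T_j\to T_{j-1}\to0.
\end{equation}
A superscript $(j)$ denotes the image of a class under the map $T\otimes\bA\to T_j$ induced by $\widetilde\chi$.

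\begin{proposition}\label{prop:koly}
The class $\kappa^{(j)}\in H^1(K,T_j)$ is torsion if $s_p(\chi)\ge2j$. If $s_p(\chi)=0$, it is torsion for every $j$.
\end{proposition}

The second assertion is a direct induction. If $\kappa^{(j-1)}$ is torsion, then after inverting $p$ we have $\kappa^{(j)}=Y^{j-1}x$ with $x\in H^1(K,T_1)[1/p]$. By \eqref{eq:control}, \eqref{eq:loc} and Proposition~\ref{prop:rec}(ii), $\res_Lx$ lies in the Kummer image. At places away from $p$ the local $H^1$ of $T_1[1/p]$ vanishes. So $x$ lies in a Selmer group of dimension $s_p(\chi)=0$.

We turn to the first assertion, working modulo $p^m$. A quantity is \emph{negligible}, written $\approx0$, if it is killed by a power of $p$ that is independent of $m$ and of the auxiliary primes, classes and Galois elements chosen below.

\subsection{Derivative classes.}
Let $\cN_m$ be the set of squarefree products of primes $\ell\nmid2N$ that are inert in $K$ and satisfy $\ell+1\equiv a_\ell\equiv0\pmod{p^m}$. For each such $\ell$ fix a generator $\sigma_\ell$ of $\Gal(K[\ell]/H)$. Put $\partial_\ell=\sum_{i=1}^{\ell}i\sigma_\ell^i$ and $\partial_c=\prod_{\ell\mid c}\partial_\ell$. Then $(\sigma_\ell-1)\partial_\ell=\ell+1-\Tr_\ell$.

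For $c\ell\in\cN_m$ the Heegner points satisfy
\begin{equation}\label{eq:euler}
\Tr_\ell y(c\ell p^n)=a_\ell\,y(cp^n),\qquad y(c\ell p^n)\equiv\Fr\,y(cp^n).
\end{equation}
The congruence holds modulo every prime above $\ell$, with $\Fr$ the $\ell$-th power Frobenius \cite[Proposition 3.7]{Gr}.

Let $\bz_c\in H^1(K[c],T\otimes\Lambda)$ be the class of the sequence $y(cp^n)$. By \eqref{eq:euler}, $\partial_c\bz_c$ is invariant modulo $p^m$ under $\Gal(K[c]/H)$. By (b) and inflation-restriction it descends uniquely to
\[
\kappa_c\in H^1(H,E[p^m]\otimes\Lambda)=H^1(K,E[p^m]\otimes\bA).
\]
This class is unramified outside $Npc$, and $\kappa_1$ is the reduction of $\kappa$. Since $K[c]\subset L$, the formula used in \eqref{eq:loc} and Proposition~\ref{prop:rec}(i) show that
\begin{equation}\label{eq:atp}
\res_L\kappa_c\ \text{ is the reduction of an element of }\ \cF\otimes_\Lambda\bA.
\end{equation}

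Let $c\ell\in\cN_m$ and fix a place of $\overline\Q$ above $\ell$. Let $\Fr\in G_\Q$ be a Frobenius element there, and $\sigma$ an inertia element lifting $\sigma_\ell$. The decomposition group in $G_K$ acts trivially on $E[p^m]\otimes\bA$, so classes restrict to homomorphisms on it.

\begin{lemma}\label{lem:fs}
We have $\kappa_{c\ell}(\sigma)=(\Fr\otimes1)\,\kappa_c(\Fr^2)$.
\end{lemma}

\begin{proof}
Let $R=\partial_cy(cp^n)$ and $R'=\partial_cy(c\ell p^n)$. Let $d,d'\in H^1(K[p^n],E[p^m])$ be the descents of the Kummer classes of $R$ and of $\partial_\ell R'$. We reduce modulo the chosen place, as in \cite[Proposition 6.2]{Gr}. From $\Fr^2-a_\ell\Fr+\ell=0$ and \eqref{eq:euler} we get
\[
d(\Fr^2)\equiv\frac{a_\ell\Fr-(\ell+1)}{p^m}R,\qquad
d'(\sigma)\equiv-\frac{(\sigma_\ell-1)\partial_\ell R'}{p^m}\equiv\frac{a_\ell-(\ell+1)\Fr}{p^m}R.
\]
As $\Fr^2$ fixes $R$ and reduction is injective on $E[p^m]$, this gives $d'(\sigma)=\Fr d(\Fr^2)$. The same computation applies to all conjugates under $\cG$.

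By linearity and Lemma~\ref{lem:reg}, $w_n^-$ times the difference of the two sides in the statement is divisible by $w_n$, for each admissible $n$. Now $w_n^-$ is not a zero divisor on $\bA/p^m$. So the difference is divisible by every $w_n^+$, and it vanishes.
\end{proof}

\subsection{The condition at $p$.}
Let $\cF_j$ be the image of $\cF\otimes_\Lambda\cO[[Y]]$ in $H^1(L,T_j)$. By Proposition~\ref{prop:rec}(ii) we have $\cF_j[1/p]=\cF_\cR/Y^j$.

\begin{lemma}\label{lem:cart}
For each $j\ge1$ there is $C$, independent of $m$, with the following property. If $x\in H^1(L,T_1/p^m)$ and $Y^{j-1}x$ is the reduction of some $z\in\cF_j$, then $p^Cx$ is the reduction of an element of $\cF_1$.
\end{lemma}

\begin{proof}
The image of $z$ in $\cF_{j-1}$ lies in $p^mH^1(L,T_{j-1})$. The torsion of $H^1(L,T_{j-1})/\cF_{j-1}$ is killed by some $p^{C_1}$. So there is $z'\in\cF_j$ such that $p^{C_1}z-p^mz'$ is in the kernel of $\cF_j\to\cF_{j-1}$. After inverting $p$ this kernel equals $Y^{j-1}\cF_1$. Hence
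\[
p^{C_2}(p^{C_1}z-p^mz')=Y^{j-1}z_1
\]
with $z_1\in\cF_1$ and $C_2$ fixed. Then $p^{C_1+C_2}x-z_1$ comes from $H^0(L,T_{j-1}/p^m)$ by \eqref{eq:ses}. The order of this group is bounded, because $E(L)$ has finite torsion.
\end{proof}

\subsection{Choice of the auxiliary primes.}
Let $T_1^*=T\otimes\cO(\chi)$. The Weil pairing $\langle\,,\rangle$ makes it the Tate dual of $T_1$. Let $S\subset H^1(K,T_1^*)$ be the inverse image of the Selmer group $H^1_f(K,T_1^*[1/p])$. It is a free $\cO$-module by (b). Its rank is $s_p(\chi^{-1})$, which equals $s_p(\chi)$ by complex conjugation.

Let $\tau$ be complex conjugation, acting on $T_\cO=T\otimes\cO$ through $T$. Its eigenspaces $T_\cO^\pm$ have rank one. For a cocycle $x$ with values in $T_1/p^m$ or in $T_1^*/p^m$, the cocycle $x^\tau(g)=\tau x(\tau g\tau)$ has values in the other module. Let $H_m=H(E[p^m])$, where we allow $m=\infty$. For $g\in G_{H_m}$ put
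\begin{equation}
[x,g]:=x((\tau g)^2)=x(g)+\tau x^\tau(g)\in T_\cO/p^m.
\end{equation}
This is additive in $x$ and in $g$.

We call $\chi$ \emph{real} if $\chi^2=1$. Then every class splits as $x=x^++x^-$ with $(x^\pm)^\tau=\pm x^\pm$. The component of $[x,g]$ in $T_\cO^\pm/p^m$ is $[x^\pm,g]=(1\pm\tau)x^\pm(g)$.

\begin{lemma}\label{lem:cheb}
\textup{(i)} If $x\in H^1(K,T_1/p^m)$ and $[x,g]\approx0$ for all $g\in G_{H_m}$, then $x\approx0$.

\textup{(ii)} There is a constant $C$ with the following properties. Let $s_1,s_2$ be part of a basis of $S$, lying in opposite eigenspaces if $\chi$ is real. Then for some $g\in G_{H_\infty}$ the $\cO$-span of $[s_1,g]$ and $[s_2,g]$ contains $p^CT_\cO$. If $\chi$ is real and $s\in S^\pm$ is primitive, then for some $g\in G_{H_\infty}$ the span of $[s,g]$ contains $p^CT_\cO^\pm$.
\end{lemma}

\begin{proof}
An element of $G_K$ acting on $V$ as a scalar of infinite order is central in $\Gal(H_m/K)$. So the kernel of restriction to $G_{H_m}$ is negligible.

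By \S\ref{sec:large}, the image of $\cO[G_K]$ has finite index in $\End(T_1)$. If $\chi$ is not real, $T_1[1/p]$ and $T_1^*[1/p]$ are not isomorphic, so the image even has finite index in $\End(T_1)\times\End(T_1^*)$.

(i) Suppose $\chi$ is not real. The pairs $(x(g),x^\tau(g))$ span a $G_K$-stable module on which $(a,b)\mapsto a+\tau b$ is negligible. Applying a fixed multiple of the idempotent $(1,0)$ gives $x(g)\approx0$. If $\chi$ is real, the $x^\pm(g)$ span a stable module on which $1\pm\tau$ is negligible. Applying fixed multiples of the elementary matrices gives $x^\pm(g)\approx0$. In both cases $x\approx0$.

(ii) The restrictions of $s_1,s_2$ to $G_{H_\infty}$ are linearly independent. If $\chi$ is not real, Schur's lemma shows that the values of $(s_1,s_2,s_1^\tau,s_2^\tau)$ span $T_\cO[1/p]^4$. So the pairs $([s_1,g],[s_2,g])$ span $T_\cO[1/p]^2$. If $\chi$ is real, they span the product of the two eigenlines, by the same argument applied to $(s_1,s_2)$. These pairs form a group, which is therefore Zariski dense in its span. Hence their determinant is not identically zero. Likewise $[s,g]$ is not identically zero. The uniformity of $C$ follows from continuity, since the pairs $(s_1,s_2)$ and the elements $s$ in question form compact sets.
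\end{proof}

\subsection{Proof of Proposition~\ref{prop:koly}.}
Call $(c,S')$ \emph{adapted} if $c\in\cN_m$ and $S'$ is a saturated submodule of $S$ whose elements, reduced modulo $p^m$, are locally trivial at the primes dividing $c$. If $\chi$ is real we also require $S'$ to be stable under $\tau$. We prove by induction on $j$ that
\begin{equation}\label{eq:claim}
\kappa_c^{(j)}\approx0\quad\text{for all adapted $(c,S')$ with $\rank S'\ge2j$.}
\end{equation}
For the pair $(1,S)$, letting $m\to\infty$ then gives the proposition.

There is nothing to prove for $j=0$. Let $j\ge1$, and let $p^C$ be the power given by \eqref{eq:claim} for $j-1$. By (b) we have $H^0(K,T_{j-1}/p^m)=0$. So for each adapted pair of rank at least $2j-2$ there is a unique class $x_c\in H^1(K,T_1/p^m)$ with
\[
p^C\kappa_c^{(j)}=Y^{j-1}x_c.
\]
It is unramified outside $Npc$. We must show that $x_c\approx0$ when the rank is at least $2j$.

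Let $g\in G_{H_m}$. Choose a finite Galois extension of $\Q$ that contains $H_m$ and trivializes $x_c$ and $S/p^m$. By Chebotarev's theorem there is a prime $\ell\nmid2NDc$ with a Frobenius element $\Fr$ equal to $\tau g$ on this extension. Then $c\ell\in\cN_m$. The localization of $s\in S$ at $\ell$ is determined by $s(\Fr^2)=[s,g]\in T_\cO/p^m$. Hence $(c\ell,S'')$ is adapted for some $S''\subset S'$ of corank at most $2$. If $\chi$ is real, we lose at most one dimension in each eigenspace.

Assume that $\rank S''\ge2j-2$, so that $x_{c\ell}$ is defined. Lemma~\ref{lem:fs} gives
\begin{equation}\label{eq:lead}
x_{c\ell}(\sigma)=\tau[x_c,g].
\end{equation}
For $s\in S'$, the local Tate pairings of $x_{c\ell}$ with $s$ add up to zero. We examine them in turn.
\begin{itemize}
\item Outside $Npc\ell$ both classes are unramified, and at the primes dividing $c$ the class $s$ is trivial. These terms vanish.
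\item At $v\mid N$ the group $H^1(K_v,T_1/p^m)$ has bounded order, so the term is negligible.
\item At $p$ the term is half of the pairing over $L$. It is negligible by \eqref{eq:atp} and Lemma~\ref{lem:cart}, since the Kummer image is isotropic.
\item At $\ell$ the term is a unit times $\langle x_{c\ell}(\sigma),s(\Fr^2)\rangle$.
\end{itemize}
With \eqref{eq:lead} we conclude that
\begin{equation}\label{eq:quad}
\langle\tau[x_c,g],[s,g]\rangle\approx0\qquad(g\in G_{H_m},\ s\in S').
\end{equation}
Polarizing this relation gives, for $g,g'\in G_{H_m}$,
\begin{equation}\label{eq:polar}
\langle\tau[x_c,g],[s,g']\rangle+\langle\tau[x_c,g'],[s,g]\rangle\approx0.
\end{equation}

\emph{First case: $\chi$ is not real, or $S'$ meets both eigenspaces.} Let $\rank S'\ge2j$. Choose $s_1,s_2\in S'$ and $g'$ as in Lemma~\ref{lem:cheb}(ii). By \eqref{eq:quad}, $[x_c,g']\approx0$. By \eqref{eq:polar}, $[x_c,g]\approx0$ for all $g$. So $x_c\approx0$ by Lemma~\ref{lem:cheb}(i).

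\emph{Second case: $\chi$ is real and $S'\subset S^\epsilon$ for a sign $\epsilon$.} Each new prime now costs at most one dimension, so \eqref{eq:quad} holds as soon as $\rank S'\ge2j-1$. It involves only $x_c^{-\epsilon}$, because the line $T_\cO^\epsilon$ is isotropic. The argument of the first case, applied with a single primitive $s\in S'$, gives
\begin{equation}\label{eq:half}
x_c^{-\epsilon}\approx0\quad\text{for all adapted $(c,S')$ with $S'\subset S^\epsilon$ and $\rank S'\ge2j-1$.}
\end{equation}

If $\rank S'\ge2j$, we may apply \eqref{eq:half} both to $c$ and to $c\ell$. Frobenius acts on tame inertia by $\ell\equiv-1\pmod{p^m}$. So the component of $x_{c\ell}(\sigma)$ in $T_\cO^\epsilon/p^m$ is $x_{c\ell}^{-\epsilon}(\sigma)$, which is negligible. By \eqref{eq:lead}, $[x_c^\epsilon,g]\approx0$ for all $g$, and so $x_c^\epsilon\approx0$. Thus $x_c\approx0$, and the induction is complete.

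\section{Proof of Theorems~\ref{th:prime} and \ref{th:almost}.}\label{sec:proof}
Both theorems follow from a divisibility that holds for any $D$ with $\Delta_D\ne0$. Put
\[
\nu_p:=\sum_\chi\Bigl\lfloor\frac{s_p(\chi)}2\Bigr\rfloor,\qquad\text{so that}\quad s_p\le h+2\nu_p.
\]

\begin{theorem}\label{th:div}
Let $D<-4$ be a fundamental discriminant satisfying the Heegner condition, and assume $\Delta_D\ne0$. Let $p\ge p_0(E)$ be a prime dividing $D$. Then $s_p(\chi)\ge1$ for every $\chi$, and the algebraic integer $M^h\Delta_D$ is divisible by $p^{\nu_p/2}$.
\end{theorem}

\subsection{A $p$-adic determinant.}
For $g\in\cG$ let $\mathcal C(g)=\Col(\bz(g,1))\in\cO_L[[X]]$. We have $\mathcal C(\gamma g)=(1+X)\mathcal C(g)$, so each $\widetilde\chi^{-1}\mathcal C$ is a function on $\Cl_D$. Take the $\fa_i$ integral and prime to $Np$, and let $g_i\in\cG$ be their Artin symbols. As in \eqref{eq:factor},
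\begin{equation}\label{eq:padic}
\mathcal P(X):=\det\bigl(\mathcal C(g_ig_j^{-1})\bigr)=\prod_\chi\mathcal C_\chi,\qquad
\mathcal C_\chi:=\sum_i\widetilde\chi(g_i)^{-1}\mathcal C(g_i).
\end{equation}
The factorization takes place in $\cR$, but $\mathcal P$ itself lies in $\cO_L[[X]]$. For this reason the powers of $p$ discarded in section~\ref{sec:koly} do no harm.

The element $g_ig_j^{-1}$ is the Artin symbol of $\fa_i\bar\fa_j$, and $F(\fa_i\bar\fa_j)=F(\fa_i\fa_j^{-1})$. So Proposition~\ref{prop:rec}(iii) gives
\begin{equation}\label{eq:value}
\mathcal P(X_0)=u_0^h\,\Delta_D.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:div}]
Suppose that $\kappa^{(j)}$ is torsion. By \eqref{eq:loc} and \eqref{eq:control},
\[
\sum_i\widetilde\chi(g_i)^{-1}\bz(g_i,1)\in\cF_\cR\cap X^j\bH_\cR=X^j\cF_\cR,
\]
where the equality is Proposition~\ref{prop:rec}(ii). Applying $\Col$ shows that $X^j$ divides $\mathcal C_\chi$ in $\cR$.

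If $s_p(\chi)=0$ for some $\chi$, Proposition~\ref{prop:koly} therefore gives $\mathcal C_\chi=0$. This contradicts \eqref{eq:value}. In general it gives that $\mathcal C_\chi$ vanishes to order at least $\lfloor s_p(\chi)/2\rfloor$ at $X=0$. Hence $\mathcal P\in X^{\nu_p}\cO_L[[X]]$. Since $X_0\in\pi\cO_L$, identity \eqref{eq:value} shows that $\Delta_D/p^{\nu_p/2}$ is integral in $\overline\Q_p$.

The embedding $\overline\Q\to\overline\Q_p$ was arbitrary, and $\nu_p$ does not depend on it. So the divisibility holds at every prime above $p$.
\end{proof}

\subsection{End of the proof.}
Let $D$ be $\rho$-spaced, with $\rho$ as in Proposition~\ref{prop:nonzero}. Then $\Delta_D\ne0$. Comparing Theorem~\ref{th:div} with Proposition~\ref{prop:size}, we obtain
\begin{equation}\label{eq:final}
\sum_{p\mid D,\ p\ge p_0}\nu_p\log p\le h\bigl(2\cL_D+\log h+O_E(1)\bigr).
\end{equation}

A large prime discriminant $D=-p$ is $\rho$-spaced. Theorem~\ref{th:div} gives $h\le s_p$, and \eqref{eq:final} together with $s_p\le h+2\nu_p$ gives the upper bound in \eqref{eq:main}. This proves Theorem~\ref{th:prime}. Inserting \eqref{eq:LD} yields \eqref{eq:four} and $\nu_p\le(\frac32+o(1))h$. Each $\chi$ with $s_p(\chi)\ge4$ contributes at least $2$ to $\nu_p$, so there are at most $(\frac34+o(1))h$ such characters. This proves Corollary~\ref{cor:four}.

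For general $D$ we have $\rank E(H)-h\le2\nu_p$ for every $p$. Since $D$ is fundamental,
\[
\sum_{p\mid D,\ p\ge p_0}\log p=\log|D|-O_E(1).
\]
This sum is positive once $\rho$ is large enough, because $|D|\ge\rho^2$. So \eqref{eq:final} implies \eqref{eq:almost}. Finally, the fundamental discriminants satisfying the Heegner condition have positive density. Almost all of them are $\rho$-spaced by Lemma~\ref{lem:density}, and almost all satisfy \eqref{eq:LD} by the zero-density theorems. This proves Theorem~\ref{th:almost}.

\begin{thebibliography}{99}

\bibitem{AI} F. Andreatta and A. Iovita, \emph{Katz type $p$-adic $L$-functions for primes $p$ non-split in the CM field}, arXiv:1905.00792.

\bibitem{Be} M. Bertolini, \emph{Selmer groups and Heegner points in anticyclotomic $\Z_p$-extensions}, Compositio Math. 99 (1995), 153--182.

\bibitem{BD} M. Bertolini and H. Darmon, \emph{Kolyvagin's descent and Mordell--Weil groups over ring class fields}, J. Reine Angew. Math. 412 (1990), 63--74.

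\bibitem{BDP} M. Bertolini, H. Darmon and K. Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. 162 (2013), 1033--1148.

\bibitem{CH} F. Castella and M.-L. Hsieh, \emph{Heegner cycles and $p$-adic $L$-functions}, Math. Ann. 370 (2018), 567--628.

\bibitem{CW} F. Castella and X. Wan, \emph{Perrin-Riou's main conjecture for elliptic curves at supersingular primes}, arXiv:1607.02019.

\bibitem{Co} R. Coleman, \emph{Division values in local fields}, Invent. Math. 53 (1979), 91--116.

\bibitem{Da} H. Darmon, \emph{A refined conjecture of Mazur--Tate type for Heegner points}, Invent. Math. 110 (1992), 123--146.

\bibitem{DI} H. Darmon and A. Iovita, \emph{The anticyclotomic main conjecture for elliptic curves at supersingular primes}, J. Inst. Math. Jussieu 7 (2008), 291--325.

\bibitem{Fo} K. Ford, \emph{The distribution of integers with a divisor in a given interval}, Ann. of Math. 168 (2008), 367--433.

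\bibitem{GS} A. Granville and H. M. Stark, \emph{ABC implies no ``Siegel zeros'' for $L$-functions of characters with negative discriminant}, Invent. Math. 139 (2000), 509--523.

\bibitem{Gr} B. H. Gross, \emph{Kolyvagin's work on modular elliptic curves}, in: $L$-functions and arithmetic, London Math. Soc. Lecture Note Ser. 153, 1991, 235--256.

\bibitem{GZ} B. H. Gross and D. B. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. 84 (1986), 225--320.

\bibitem{HG} M. J. Hopkins and B. H. Gross, \emph{Equivariant vector bundles on the Lubin--Tate moduli space}, Contemp. Math. 158 (1994), 23--88.

\bibitem{Ho} B. Howard, \emph{The Heegner point Kolyvagin system}, Compos. Math. 140 (2004), 1439--1472.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{KM} N. M. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Stud. 108, 1985.

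\bibitem{Kn} M. Kneser, \emph{Lineare Abh\"angigkeit von Wurzeln}, Acta Arith. 26 (1975), 307--308.

\bibitem{Ko} S. Kobayashi, \emph{Iwasawa theory for elliptic curves at supersingular primes}, Invent. Math. 152 (2003), 1--36.

\bibitem{LN} A. Lei and P. Neamti, \emph{Anticyclotomic Iwasawa theory at potentially ordinary primes}, arXiv:2611.03195.

\bibitem{MV} Ph. Michel and A. Venkatesh, \emph{Heegner points and non-vanishing of Rankin/Selberg $L$-functions}, in: Analytic number theory, Clay Math. Proc. 7, 2007, 169--183.

\bibitem{Ne} J. Nekov\'a\v r, \emph{On the parity of ranks of Selmer groups IV}, Compos. Math. 145 (2009), 1351--1359.

\bibitem{OA} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\operatorname{Re}s>7/8$}, preprint, 30 September 2026, \texttt{github.com/openai/math}.

\bibitem{Ro} D. E. Rohrlich, \emph{Galois conjugacy of unramified twists of Hecke characters}, Duke Math. J. 47 (1980), 695--703.

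\bibitem{Se} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972), 259--331.

\bibitem{ST} J.-P. Serre and J. Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. 88 (1968), 492--517.

\bibitem{T1} N. Templier, \emph{A nonsplit sum of coefficients of modular forms}, Duke Math. J. 157 (2011), 109--165. Section numbers refer to the arXiv version of February 2009.

\bibitem{T2} N. Templier, \emph{Sur le rang des courbes elliptiques sur les corps de classes de Hilbert}, arXiv:0811.2260.

\end{thebibliography}

\end{document}
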